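# Tutte's 3-flow and 5-flow conjectures for highly cyclically connected graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tutte's 3-flow and 5-flow conjectures are equivalent to their restrictions to 5-regular and cubic graphs, respectively. We prove both for all such graphs whose cyclic edge-connectivity exceeds an absolute constant. For cubic graphs we prove more: large cyclic edge-connectivity forces circular flow number at most $4+\varepsilon$.

## 1. Introduction

Tutte conjectured that every 4-edge-connected graph has a nowhere-zero 3-flow, and that every bridgeless graph has a nowhere-zero 5-flow. It is well known that it suffices to treat 5-regular graphs in the first case and cubic graphs in the second.

Hertrich, Schröder and Steiner [4] proved that the cells of every drawing of a 4-edge-connected graph can be 3-coloured. They proposed a conjecture that would turn this into a proof of the 3-flow conjecture. Their conjecture is false (Section 7), so we work with flows directly.

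The *circular flow number* $\phi(G)$ is the least $r$ such that some orientation of $G$ carries a circulation with values in $[1,r-1]$. For an integer $k$, a nowhere-zero $k$-flow exists exactly when $\phi(G)\le k$. A graph is *cyclically $K$-edge-connected* if it is connected, has at least $K$ vertices, and has no cut of fewer than $K$ edges with a cycle on each side.

**Previous results.**

- Lovász, Thomassen, Wu and Zhang [11], improving on Thomassen [18], found nowhere-zero 3-flows in 6-edge-connected graphs. Prałat and Wormald [15] found them in almost all 5-regular graphs.
- Seymour [16] proved the 6-flow theorem. Kochol [9] reduced the 5-flow conjecture to cyclically 6-edge-connected cubic graphs.
- Steffen [17] proved the 5-flow conjecture for cubic graphs with cyclic edge-connectivity at least $\frac52 o-3$, where $o$ is the least number of odd cycles in a 2-factor. Mazzuoccolo and Steffen [13] proved it for cyclically 6-edge-connected cubic graphs with $o\le4$.
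- Jafari [7] recently proved that $\lambda$-edge-connected graphs have $\phi<2\lambda/(\lambda-2)$. This gives $10/3$ for $\lambda=5$ and $6$ for $\lambda=3$.

To our knowledge, no constant cyclic connectivity was known to suffice for either conjecture.

**Theorem 1.** There are constants $K$ and $\varepsilon_0>0$ such that every cyclically $K$-edge-connected 5-regular graph has $\phi\le3-\varepsilon_0$. In particular, it has a nowhere-zero 3-flow.

**Theorem 2.** For every $\varepsilon>0$ there is $K$ such that every cyclically $K$-edge-connected cubic graph has $\phi\le4+\varepsilon$. In particular, for an absolute constant $K$, every such graph has a nowhere-zero 5-flow.

The constant 4 is optimal, since non-bipartite cubic graphs have $\phi\ge4$. Theorem 2 is an asymptotic form of the Jaeger–Swart conjecture [6] that cyclically 7-edge-connected cubic graphs have $\phi\le4$. Our constants are very large, and the full conjectures of Tutte remain open.

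**Method.** Following Jaeger [5], we look for signs on the vertices that are well balanced across every cut. Sections 3 and 4 show that an approximate solution with spare capacity can be made exact by a few sign changes. We locate these changes using the Kadison–Singer theorem, in the spirit of work on spectrally thin trees [1, 2]. Sections 5 and 6 construct the approximate solutions, starting, as in [17], from signs that alternate along a 2-factor. The 5-regular case uses a peeling argument of Karp–Sipser type [8], whose recursion we arrange to be exactly linear.

## 2. Preliminaries

In Sections 2–6, $G=(V,E)$ is $\Delta$-regular with $\Delta\in\{3,5\}$ and cyclically $K$-edge-connected. The constant $K$ is always chosen last.

Write $d(X)$ for the number of edges leaving $X$, and $d_c(X)$ for their total weight under a weighting $c$. For a function $b$ on vertices, put $b(X)=\sum_{v\in X}b(v)$. Write $B(v,r)$ for a ball. A *bond* is a set $X$ such that $X$ and its complement are both connected. A *flow* is any antisymmetric function $f$ on directed edges, and $\partial f(v)$ is its net outflow at $v$. Orientations are flows with values $\pm1$.

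A nonempty set inducing a forest has $d(X)\ge(\Delta-2)|X|+2$. It follows that $G$ has girth at least $K/3$: the complement of a shorter cycle would be a forest no larger than the cycle, giving $|V|<K$. We call a length *short* if it is bounded in terms of constants chosen before $K$. Thus $G$ has no short cycles. Also, $|V|$ is even and $G$ is $\Delta$-edge-connected. So $G$ has a perfect matching, and hence a 2-factor.

We use the following results.

**(T1) Max-flow min-cut.** If $b(V)=0$, there is a flow with $\partial f=b$ and $|f|\le c$ exactly when $|b(X)|\le d_c(X)$ for all $X$. In a connected graph it suffices to check bonds. If $c\equiv1$ and $b(v)\equiv\deg v\pmod2$ for all $v$, then $f$ can be chosen to be an orientation.

**(T2) Marcus–Spielman–Srivastava [12, Theorem 1.4].** Let $u_i$ be independent, finitely supported random vectors with $\|u_i\|^2\le\eta$ and $\sum\mathbb E\,u_iu_i^{\mathsf T}\preceq\eta I$. Then some outcome has $\sum u_iu_i^{\mathsf T}\preceq4\eta I$. (To reach the form in [12], rescale and add deterministic vectors.)

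**(T3) Jafari [7]; see also [14].** If a multigraph is $2k$-edge-connected and $x$ is a real function on its vertices with integer sum, there is a flow $h$ with $|h|\le1/(2k)$ such that $x+\partial h$ is integer-valued.

**(T4) Lovász [10].** In an Eulerian multigraph, any vertex can be completely split off while preserving the local edge-connectivities between the other vertices.

**(T5) Local lemma.** Consider finitely many events determined by independent variables. Suppose that, for each event, the events sharing a variable with it (including itself) have total probability at most $1/4$. Then some outcome avoids them all.

Suppose that $\sigma:V\to\{\pm1\}$ and $\alpha>1$ satisfy

$$\sigma(V)=0,\qquad \alpha|\sigma(X)|\le d(X)\quad\text{for every bond }X.\tag{1}$$

By (T1), there is an orientation with net outflow $\sigma$. In every cut, the numbers of arcs in the two directions have ratio at most $(\alpha+1)/(\alpha-1)$. Hoffman's circulation theorem then gives

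$$\phi(G)\le 2\alpha/(\alpha-1).\tag{2}$$

We also need three elementary facts about graphs of maximum degree at most 5. First, if every vertex of $Y$ is within distance $r$ of $Y'$, then

$$|X\cap Y|\le5^{r+1}\bigl(|X\cap Y'|+d(X)\bigr)\quad\text{for all }X.\tag{3}$$

Second, a connected graph with at least $t$ marked vertices can be partitioned into connected parts, each with between $t$ and $5t$ marked vertices. To see this, split a spanning tree into as many parts with at least $t$ marks as possible. In each part, direct every edge away from a side with fewer than $t$ marks, and consider a sink.

**Lemma 3.** Let $L=\ell^25^{N+5}$. Consider a family of closed non-backtracking walks, each of length at least $L$, that together use every edge at most twice. One can select subwalks of length $\ell$, pairwise at distance more than $N$, so that any $L$ consecutive edges of any of the walks contain a selected subwalk.

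*Proof.* Cut the walks into intervals of length between $L/4$ and $L/2$. In each, take $\lfloor L/(4\ell)\rfloor$ consecutive subwalks of length $\ell$ as candidates. Each candidate is within distance $N$ of at most $100\ell5^N$ others, and each interval has at least twice that many candidates. Haxell's independent transversal theorem [3] selects one from each interval. ∎

## 3. A well-spread set that few cuts divide

**Lemma 4.** For every $J\ge1$ there is $C$ such that the following holds for all $N\ge1$ and $A\ge2^{CN}$. Let $W$ have maximum degree at most 5 and girth at least $A$, and let $Z$ be its set of vertices of degree at most 2. There is $S\subseteq V(W)$, with pairwise distances more than $2N$, such that for every $X\subseteq V(W)$:

1. $|X|\le A\bigl(|X\cap S|+|X\cap Z|+d(X)\bigr)$;
2. $X$ divides at most $2d(X)/J$ vertices of $S$.

Here $X$ *divides* $v$ if $B(v,N)$ contains a connected $J$-vertex subset of $X$ and a connected $J$-vertex subset of its complement.

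*Proof.* Cuts and balls refer to $W$. Put $r=C_1N$, where $C_1$ is a multiple of 3 that is large in terms of $J$. Implied constants are absolute.

Regard flows as vectors in $\mathbb R^{E(W)}$. Let $\Pi$ be the orthogonal projection onto $(\ker\partial)^\perp$, so $\Pi\theta$ is a linear function of $\partial\theta$. Let $g_X$ be the flow with value 1 on each edge leaving $X$ and 0 elsewhere. Then $\Pi g_X=g_X$, $\|g_X\|^2=d(X)$ and $\langle\theta,g_X\rangle=\partial\theta(X)$.

*Test flows.* Let $U$ be the set of vertices at distance more than $N+r+1$ from $Z$. For $v\in U$, let $\mathcal P_v$ be the set of directed paths of positive length in $B(v,N+1)$. It has at most $p=5^{2N+4}$ members.

Extend $P\in\mathcal P_v$ at each end by $r$ steps of non-backtracking random walk. Let $\theta_P$ be the expected unit flow along the extended path. Then $\partial\theta_P$ is a difference of two probability measures with atoms at most $2^{-r}$, so $\|\partial\theta_P\|^2\le2^{1-r}$.

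Each edge lies on $P$ for only $2^{O(N)}$ pairs $(v,P)$, and the non-backtracking transition matrix on directed edges is doubly substochastic. Hence $\sum_{v,P}|\theta_P(e)|\le2^{O(N)}r$ for every $e$. Also $\|\theta_P\|_1=O(r)$. Cauchy–Schwarz gives

$$\sum_{v\in U}\sum_{P\in\mathcal P_v}\langle\theta_P,g\rangle^2\le\Lambda\|g\|^2\quad\text{for all }g,\qquad\text{where }\Lambda=2^{O(N)}r^2.\tag{4}$$

*Most test flows are nearly circulations.* Put

$$\lambda(v)=\sum_{P\in\mathcal P_v}\|\Pi\theta_P\|^2,\qquad \eta=\frac1{4pJ},\qquad t=2^{r/3}.$$

Partition each component meeting $U$ into connected cells of size between $t$ and $5t$, and choose a base vertex in each cell. Routing along spanning trees of the cells gives a flow $\psi_P$ such that $\partial(\theta_P-\psi_P)$ is supported on the base vertices of cells meeting $B(v,N+r+1)$. It satisfies

$$\|\psi_P\|^2\le(5t)^2\|\partial\theta_P\|^2\le50/t.$$

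Fix $X$, and let $\mathcal L$ be the span of the vectors $\Pi(\theta_P-\psi_P)$ for $v\in X\cap U$ and $P\in\mathcal P_v$. Each cell involved either lies in $X$ or is within distance $N+r+1$ of a cut edge. So

$$\dim\mathcal L\le|X|/t+2^{O(r)}d(X).$$

The distance from $\Pi\theta_P$ to $\mathcal L$ is at most $\|\psi_P\|$. Applying (4) to an orthonormal basis of $\mathcal L$ therefore gives

$$\sum_{v\in X\cap U}\lambda(v)\le\Lambda\dim\mathcal L+\frac{50p}{t}|X|\le\frac\eta2|X|+2^{O(r)}d(X),$$

provided $C_1$ is large. Thus at most $|X|/2+2^{O(r)}d(X)$ vertices of $X\cap U$ have $\lambda(v)>\eta$.

Let $S_0$ be a maximal subset of $\{v\in U:\lambda(v)\le\eta\}$ with pairwise distances more than $2(N+r+1)$. By (3),

$$|X|\le2^{O(r)}\bigl(|X\cap S_0|+|X\cap Z|+d(X)\bigr)\quad\text{for all }X.\tag{5}$$

*Selection.* Put $s=\lceil p\Lambda/\eta\rceil$. Partition each component having at least $s$ points of $S_0$ into connected parts with between $s$ and $5s$ such points. Form $S$ by choosing one of these points from each part, uniformly and independently.

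Every other component meets $Z$. Otherwise it would contain a cycle, and so at least $A$ vertices, contradicting (5) when $C$ is large. Consequently

$$|X\cap S_0|\le5s\bigl(|X\cap S|+|X\cap Z|+d(X)\bigr).$$

Together with (5), this proves assertion 1 for every choice of $S$.

Let $u_v=(\Pi\theta_P)_{P\in\mathcal P_v}\in(\mathbb R^{E(W)})^p$, padded with zeros. For $v\in S_0$ we have $\|u_v\|^2\le\eta$. By (4) and Cauchy–Schwarz, $\sum_{v\in S_0}u_vu_v^{\mathsf T}\preceq p\Lambda I$. So (T2) gives a choice of $S$ with $\sum_{v\in S}u_vu_v^{\mathsf T}\preceq4\eta I$. Testing against $g_X$ in each of the $p$ blocks yields

$$\sum_{v\in S}\sum_{P\in\mathcal P_v}\bigl(\partial\theta_P(X)\bigr)^2\le d(X)/J.\tag{6}$$

The balls $B(v,N+r+1)$ for $v\in S$ are disjoint trees. At most $d(X)/J$ of them contain $J$ or more cut edges. Consider any other such ball whose centre $v$ is divided, and root it at $v$.

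A connected $J$-vertex subset of $B(v,N)$ has at least $J+1$ children outside itself. One of the corresponding branches, including its top edge, contains no cut edge. Hence there are $a,b\in B(v,N+1)$ such that $a$ and its descendants in the ball lie in $X$, while $b$ and its descendants lie outside $X$. The path $P$ from $a$ to $b$ has $\partial\theta_P(X)=1$. By (6), there are at most $d(X)/J$ such vertices $v$. ∎

## 4. Absorbing a small error

Fix $0<\varepsilon<1$ and put $J=\lceil22/\varepsilon\rceil$. A bond is *wide* if both sides have at least $J$ vertices.

**Proposition 5.** There is $C=C(\varepsilon)$ with the following property. Let $R,q\ge1$ be integers, let $A=2^{CR}$, and let $K$ be large in terms of $\varepsilon,R,q$.

Let $M\subseteq G$ have minimum degree at least 2. Put $\omega=1$ on $E(M)$ and $\omega=1/q$ on the other edges of $G$. Let $W$ be a graph of girth at least $A$ with $V(W)\subseteq V(M)$, whose edges are represented by edge-disjoint trails of $M$ with the same ends. Assume:

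- **(a)** The set $Z$ of vertices of degree at most 2 in $W$ satisfies $|X\cap Z|\le|X\cap V(W)|/(2A)+3d_\omega(X)$ for all $X\subseteq V$.
- **(b)** Certain vertices are called *ports*. Every vertex of $W$ is within $W$-distance $R$ of a port. For each port $u$, the ball $B_G(u,2J)$ is a subgraph of both $M$ and $W$.

Let $\rho$ be a function supported on $V(W)$, with $|\rho|\le\varepsilon/(20A)$ and $\rho(V)\in\mathbb Z$.

Then there are a set $T$ of ports with disjoint balls $B(u,2J)$, and $z:T\to\{-1,0,1\}$ with $z(T)=\rho(V)$, such that the following holds. If $\zeta=\sum_{u\in T}\zeta_u$, where $\zeta_u$ is supported on $B(u,J)$, has sum $z(u)$ and has $\|\zeta_u\|_1\le3$, then

$$|\zeta(X)-\rho(X)|\le\varepsilon\,d_\omega(X)\quad\text{for every wide bond }X.$$

*Proof.* Note that $d_W(X\cap V(W))\le d_\omega(X)$. Apply Lemma 4 to $W$ with $N=R+2J$. Obtain $T$ by replacing each point of $S$ with a port within $W$-distance $R$. The connecting paths are disjoint, so $|X\cap S|\le|X\cap T|+d_\omega(X)$. Assertion 1 and (a) now give

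$$|X\cap V(W)|\le10A\bigl(|X\cap T|+d_\omega(X)\bigr).$$

Hence $|\rho(X)|\le\frac\varepsilon2\bigl(|X\cap T|+d_\omega(X)\bigr)$. Apply (T1) after adding a vertex adjacent to $T$. This gives a function $x$ supported on $T$ with

$$|x|\le\varepsilon/2,\qquad|\rho(X)-x(X)|\le\tfrac\varepsilon2d_\omega(X)\quad\text{for all }X.\tag{7}$$

In particular, $x(T)=\rho(V)$ is an integer.

Each ball $B_u=B(u,J)$, $u\in T$, has $d_\omega(B_u)=k$, where $k=(\Delta-2)|B_u|+2\ge J$. We claim that every cut with one whole ball on each side has weight at least $k$. This is clear if the cut has at least $K\ge qk$ edges. Otherwise one side $X$ induces a forest, and

$$d_\omega(X)\ge2+\sum_{v\in X\cap V(M)}(\deg_Mv-2)\ge k.$$

Contract the balls and replace each edge $e$ by $2q\omega(e)$ parallel edges. Split off all other vertices using (T4). The result is a $2qk$-edge-connected multigraph on $T$ with degrees at most $2qk$, and splitting has increased no cut.

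By (T3), there is an integer function $z$ with $z(T)=x(T)$ and $|z-x|\le1$, such that

$$|z(X')-x(X')|\le d_\omega(X')/k$$

whenever $X'$ splits no ball $B_u$. (If $|T|\le1$, take $z=x$.) Since $|x|<1$, we have $|z|\le1$.

Suppose a wide bond $X$ splits $m$ of the balls $B_u$. For each of them, $B(u,2J)$ contains connected $J$-vertex subsets of both sides. So $m\le2d_\omega(X)/J$ by Lemma 4. Let $X'$ be the union of $X$ and these balls. Then

$$|\zeta(X)-x(X)|\le4m+\frac{d_\omega(X)+km}{k}\le\frac{11}{J}d_\omega(X)\le\frac\varepsilon2d_\omega(X).$$

Combine this with (7). ∎

## 5. Cubic graphs: proof of Theorem 2

Fix $0<\varepsilon\le1/25$. Take $J$ and $C$ from Section 4, and put $k=\lceil\log_2(1/\varepsilon)\rceil$, so that $2k+10\le J$. Let $R$ be large, put $A=2^{CR}$, and choose $h=O(R)$ with $2^{-h}\le\varepsilon/(20A)$. Implied constants here depend only on $\varepsilon$.

**Windows and stretches.** Let $F$ be a 2-factor, with a direction of traversal on each cycle. Apply Lemma 3 to its cycles with $\ell=2^R$ and $N=2(h+R+2J)$, so $L=2^{O(R)}$. Call the selected paths *windows*. Call the paths of $F$ left after deleting their vertices *stretches*.

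Independently give each stretch one of its two alternating sign patterns, uniformly at random. Continuing the patterns of the two adjacent stretches gives each window a *left pattern* and a *right pattern*. These are either equal or opposite.

**Tails.** Write $v'$ for the neighbour of $v$ along the edge not in $F$. Put $V_0=\{v\}$, and let $V_{j+1}$ consist of the $F$-neighbours of the vertices $x'$ with $x\in V_j$. The tree traced up to $V_k$ is the *tail* of $v$. We only use tails that avoid the windows, except possibly at $v$.

Call $v$ *$s$-good* if $x'$ has sign $-s$ for all $x\in V_0\cup\dots\cup V_{k-1}$. This prescribes the patterns of $2^k-1$ different stretches.

The *tail flow* starts with amount $s$ at $v$, follows the edges $xx'$, and splits equally at each $x'$. It delivers $s2^{-k}$ to each vertex of $V_k$. If $v$ is $s$-good, it runs from the negative end to the positive end of every $F$-edge it uses.

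An edge of a window is *good* if both ends are $s$-good, where $s$ is the sign of its left end in the left pattern.

Let $p_0p_1\dots p_9$ follow $F$. Call $p_0$ a *port* if $B(p_0,2J)$ meets no window and, with $s$ the sign of $p_0$,

- $p_0,p_1,p_3,p_4$ are $s$-good, and
- $p_5,p_6,p_8,p_9$ are $(-s)$-good.

**Choosing the patterns.** Disjoint edges of a window are good independently, each with probability $\Omega(1)$. So the probability that a given window has no good edge is $\exp(-\Omega(2^R))$.

A ball $B(v,R+2J)$ meets at most one window, and meets each window or stretch in $O(R)$ vertices. Thus $B(v,R)$ contains $\Omega(2^R/R)$ vertices that are ports independently, each with probability $\Omega(1)$. The probability that it contains no port is $\exp(-\Omega(2^R/R))$.

Each of these bad events shares variables with only $2^{O(R)}$ others. For large $R$, (T5) gives patterns avoiding all of them.

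Let $\sigma$ follow the patterns on the stretches, and on the windows whose two patterns agree. In every other window, change from the left pattern to the right pattern across a good edge. Both ends of that edge then have the same sign $s$ and are $s$-good.

**An approximate solution.** Send one unit from $+$ to $-$ along each bichromatic $F$-edge. The net outflow is $2\sigma$, except at the ends of monochromatic $F$-edges, where it is $\sigma$. Add the tail flows of these ends. All values remain at most 1 in absolute value.

Now spread the amount arriving at each leaf of a tail evenly over its descendants $h$ steps further from the window. Different leaves use disjoint trees. We obtain

$$2\sigma=\partial f+\rho,\qquad|f|\le1+\varepsilon,\qquad|\rho|\le2^{-h}.\tag{8}$$

**Correction.** Since $\sigma(V)$ is even, $\rho(V)/4$ is an integer. Apply Proposition 5 to $\rho/4$, with $M=W=G$ and $q=1$.

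At a port $u$, the triples $p_1p_2p_3$ and $p_6p_7p_8$ have sign sums $1$ and $-1$, in some order. If $z(u)\ne0$, let $\zeta_u$ be the restriction of $\sigma$ to the triple with sum $z(u)$. Otherwise let $\zeta_u=0$. Then $\sigma'=\sigma-2\zeta$ reverses the chosen triples, and $\sigma'(V)=0$. For wide bonds, (8) gives

$$2|\sigma'(X)|\le(1+5\varepsilon)d(X).\tag{9}$$

It remains to check (9) when $X$ is a tree with fewer than $J$ vertices. If $X$ contains no reversed vertex, use (8) and $|X|<d(X)$.

Otherwise $X\subseteq B(u,2J-1)$ for a port $u\in T$. The ball $B(u,2J)$ has exactly two monochromatic $F$-edges under $\sigma'$, and their four ends are good for their own signs. Repeat the flow construction in this ball, continuing from each leaf of a tail along a path to the boundary. This flow has values at most $1+\varepsilon$ and net outflow $2\sigma'$ on $X$, which gives (9).

By (1) and (2), $\phi(G)\le4/(1-5\varepsilon)$. ∎

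## 6. Five-regular graphs: proof of Theorem 1

In Proposition 5 take $\varepsilon=1/240$ and $R=2J$. This fixes $A$. Choose $r_0>2J$ so that a ball of radius $r_0$ has at least $20A/\varepsilon$ vertices. Let $F$ be a 2-factor and let $H=G-E(F)$, a cubic graph.

If signs alternate along $F$, then $F$ supplies $2\sigma$ of the required outflow $3\sigma$. We will orient $H$ to supply the rest, apart from small errors at planted trees. These trees will also provide the spare capacity needed for Proposition 5.

### 6.1 The construction

**Routes.** Choose a cyclic order of the $H$-edges at each vertex. Always leaving by the next edge partitions the directed edges of $H$ into closed non-backtracking walks. Use Lemma 3 to select directed 3-edge paths in these walks, called *routes*, pairwise at distance more than $10r_0$. Along each walk, assign the routes to classes $1,\dots,10$ in turn. There is then a constant $L_0$ such that:

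> **(R)** For each $j$, every directed edge of $H$ can be continued, in at most $L_0$ steps in $H$, to a path whose last three new edges form a route of class $j$.

**Gadgets.** We attach a *gadget* to each route $t\,y\,w\,x$. Choose a vertex $o$ at distance $r_0$ from $x$ along $F$. The *core* is $Q=B_G(o,r_0)$, and the *legs* are the $H$-edges leaving $Q$.

Each boundary vertex of $Q$ has two or three legs. Declare two of them *reversible*. The vertex $x$ has three legs; there, choose the two other than $xw$, and call $xw$ the *special leg*.

For every leg, writing $w$ for its outer end, choose an $H$-path $z\,y\,w\,y'z'$ that does not use the leg. For the special leg, let $y$ be the vertex of the route and choose $z\ne t$. Let $Q^+$ be the tree formed by the core, the legs and these paths. The *sites* of the gadget are the vertices outside $Q^+$ joined to it by an $F$-edge.

**Windows.** Let $\ell$ be a large constant, chosen in Lemma 7. Apply Lemma 3 to $F$ with $N=2$, obtaining windows of length $\ell$ and stretches of length $O(\ell^2)$.

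The balls $B(o,2r_0)$ of different gadgets are more than $4r_0$ apart. So in each window we can choose at least $\ell/5$ pairwise nonadjacent inner vertices outside these balls. These are the *sites* of the window.

The *star* of a site consists of its three $H$-edges. The stars, the components of the forests $Q^+-E(F)$, and the remaining single vertices partition $V$ into subtrees of $H$. Call these subtrees *units*. Their sizes are bounded independently of $\ell$.

**Random signs.** Independently and uniformly choose an alternating pattern for each stretch, an alternating pattern for each tree $Q^+$, and an order of the three edges of each star.

Each site will be *active* or *passive*. A site is *unanimous* if the three leaves of its star have the same sign. It *fires* if it is active and unanimous, and it then takes the sign opposite to its leaves.

*Step 1.* Give each stretch its pattern. Consider a window, with left and right patterns as in Section 5.

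- If the patterns agree, use the common pattern and make all sites passive.
- Otherwise, the sites are active from left to right up to and including the first unanimous one, and passive afterwards. Use the left pattern before the firing site and the right pattern after it. If no site fires, use the left pattern throughout.

Call the resulting signs $\tau$.

*Step 2.* A gadget is *planted* if all its sites are unanimous under $\tau$. A site of a gadget is active if all the other sites of that gadget are unanimous, and $\tau$ differs from the gadget's pattern at the site's neighbour in $Q^+$.

Obtain $\sigma$ from $\tau$ by using the gadget's pattern on $Q^+$ for every planted gadget, and giving firing sites their prescribed signs. Leaves of stars keep their signs. From now on, "core" means the core of a planted gadget.

Suppose every window has a unanimous site. Then every $F$-edge not incident with a firing site is bichromatic, and the two $F$-neighbours of a firing site have opposite signs.

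**Twenty partial orientations.** The *natural* direction of a bichromatic edge is from $+$ to $-$. For each $i\in\{1,2\}$ and $j\in\{1,\dots,10\}$, fix the directions of some edges outside the cores, as follows.

1. Direct the two $F$-edges at a firing site as a path from its positive $F$-neighbour to its negative one. Direct all other $F$-edges naturally.
2. At a firing site, direct all three star edges naturally. At an active site that does not fire, direct the first bichromatic star edge naturally.
3. At each leg of a planted gadget:
   - if $i=2$ and the leg is reversible, direct it against its natural direction, and direct $wy,wy'$ naturally;
   - otherwise, direct $yz,y'z'$ naturally, and also direct the leg naturally unless it is a special leg of class $j$.

Let $H_{ij}$ consist of the $H$-edges outside the cores that are not fixed. It is defined whether or not every window has a unanimous site. Its only vertices of degree 1 are the core ends of special legs of class $j$. We call these *roots*. All other core vertices are isolated in $H_{ij}$.

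A vertex $v$ outside the cores has degree 0, 2 or 3 in $H_{ij}$. When every window has a unanimous site, its fixed edges give it net outflow $2\sigma(v)$ if that degree is 3, and $3\sigma(v)$ otherwise.

### 6.2 The relevant signs remain independent

The *shape* of a star is its set of fixed edges. The shape of a unit in $Q^+$ records whether its gadget is planted. Other units have only one shape. The shapes determine every $H_{ij}$, and all $H$-edges between different units belong to $H_{ij}$.

**Lemma 6.** Let $U$ be a ball of short radius in $H$.

1. The pairs (shape, signs) of the units meeting $U$ are independent.
2. Condition on these shapes. In any one component of $H_{ij}[U]$, the vertices with degree 3 in $H_{ij}$ have independent uniform signs.
3. Each unit is contained in $H_{ij}$ with probability at least $1/2$. Each gadget is planted with probability bounded below independently of $\ell$.

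*Proof.* Let $\Gamma_1$ consist of $F$ and the window stars, and let $\Gamma$ consist of $F$ and all units. The sign $\tau(v)$ depends only on stretches reached from $v$ by short walks in $\Gamma_1$. The shape and signs of a unit depend only on stretches, gadgets and stars reached by short walks in $\Gamma$.

Two vertices joined by a short path with an edge outside $\Gamma$ cannot also be joined by a short walk in $\Gamma$, because $G$ has no short cycles. So distinct units meeting $U$ depend on disjoint sets of variables. This proves assertion 1. The same argument for $\Gamma_1$ gives the independence statements about $\tau$ used below.

Negating all patterns negates all signs and preserves all shapes and activities. Hence any single sign is uniform given the shapes. By assertion 1, it suffices to check assertion 2 within each unit, one component at a time.

*A unit of a planted gadget.* Each component has at most one vertex of degree 3, namely $z$ or $z'$ at a reversed leg, or $w$ at an unfixed special leg. There is nothing more to check.

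*A unit of an unplanted gadget.* Its signs are those of $\tau$. They are independent and uniform. They are also independent of the signs of the leaves of the gadget's stars, which determine whether it is planted.

*A star with leaves $a,b,c$.* Let $s$ be the sign the site takes if it does not fire. For a window site, this comes from the left pattern if the site is active and from the right pattern if it is passive. The leaf signs are independent and uniform, and independent of the pair (activity, $s$). Given the activity, $s$ is uniform.

- If no edge is fixed, the site is passive. All four signs are independent and uniform.
- If three edges are fixed, no vertex of degree 3 remains.
- If only the edge to $a$ is fixed, then $a$ has sign $-s$, and the vertices of degree 3 are $b$ and $c$. Their signs are $(s,s)$, $(s,-s)$ or $(-s,s)$, with relative weights $1,\frac12,\frac12$. Since $s$ is uniform, the pair is uniform.

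For assertion 3, a site can be active only if two independent uniform patterns disagree. A gadget with $m$ sites is planted with probability $4^{-m}$. ∎

### 6.3 Completing the orientations

Fix $i,j$ and a sign $s$. Every directed edge of $H_{ij}$ is *$0$-blocked*. A directed edge $(u,v)$ is *$(n+1)$-blocked* if $v$ is not a root and the following holds for the edges $(v,w)$ of $H_{ij}$ with $w\ne u$:

- if $\sigma(v)=s$, all of them are $n$-blocked;
- if $\sigma(v)=-s$, at least one of them is $n$-blocked.

An $(n+1)$-blocked edge is also $n$-blocked.

**Lemma 7.** There are constants $\ell$ and $D$ such that, in some outcome, every window has a unanimous site and no edge is $D$-blocked for any $i,j,s$.

*Proof.* All balls considered have short radius. Given the shapes, let $q_n(e)$ be the probability that non-backtracking random walk in $H_{ij}$, started with the directed edge $e$, makes $n$ further steps. The walk stops only at roots. Put $q_n(e)=0$ if $e$ is not in $H_{ij}$. We claim that

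$$\Pr(e\text{ is }n\text{-blocked}\mid\text{shapes})=q_n(e).\tag{10}$$

Use induction on $n$. The step is immediate when the head of $e$ has degree 1 or 2. When it has degree 3, let $E_1,E_2$ be the events that the two continuing edges are $(n-1)$-blocked. By Lemma 6, the sign of the head is uniform and independent of these events. The required probability is therefore

$$\tfrac12\Pr(E_1\cap E_2)+\tfrac12\Pr(E_1\cup E_2)=\tfrac12\bigl(\Pr E_1+\Pr E_2\bigr),$$

which proves (10).

Next, there are $C_0,\kappa>0$, independent of $\ell$, such that

$$\mathbb E\bigl[q_n(e)\mid\text{shape of the unit containing the initial vertex of }e\bigr]\le C_0e^{-\kappa n}.\tag{11}$$

To see this, reveal each shape when the walk enters its unit. Within boundedly many steps the walk stops or enters a new unit. At that moment all units ahead are unrevealed. Take the path from (R) to a route of class $j$. By Lemma 6, with probability bounded below, the route's gadget is planted, all earlier units on the path lie in $H_{ij}$, and the walk follows the path to its root. Iterating gives (11).

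Fix $k$ with $C_0e^{-\kappa k}\le\kappa/4$, and put $D=\ell+k$. For a directed $H$-path $P$ of length $\ell$, let $A_P$ be the following event: $P\subseteq H_{ij}$, and at every inner vertex of degree 3 and sign $s$, the third edge, directed away from $P$, is $k$-blocked. If some edge is $D$-blocked, then some $A_P$ occurs.

If $P\subseteq H_{ij}$ has $m$ inner vertices of degree 3, put $\pi(P)=2^{-m}$. If $P\not\subseteq H_{ij}$, put $\pi(P)=0$. By Lemma 6 and (10),

$$\Pr(A_P\mid\text{shapes})=\pi(P)\prod_e\bigl(1+q_k(e)\bigr),$$

where $e$ ranges over the third edges. Given only the shapes of units meeting $P$, the number $\pi(P)$ is determined and the factors are independent. So (11) gives

$$\Pr(A_P)\le e^{\kappa\ell/4}\,\mathbb E\,\pi(P).$$

Summing $\pi(P)$ over all paths whose $n$-th edge is a given $e$ gives $q_{n-1}(\bar e)\,q_{\ell-n}(e)$, where $\bar e$ is the reverse of $e$. One of these two indices is at least $(\ell-1)/2$. By (11), for every vertex $v$,

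$$\sum_{P\ni v}\Pr(A_P)=O\bigl(\ell e^{-\kappa\ell/4}\bigr).\tag{12}$$

The probability that a given window has no unanimous site is at most $(3/4)^{\ell/5}$.

Each bad event is determined by the shapes and signs of $O(\ell)$ units within bounded distance of its path or window. Each unit depends on $O(\ell)$ variables, and each variable affects $O(\ell^3)$ units. By (12), the bad events sharing a variable with a given one, over all 40 choices of $i,j,s$, have total probability at most $\ell^{O(1)}e^{-\Omega(\ell)}$. For large $\ell$, (T5) applies. ∎

Fix an outcome from Lemma 7.

**Lemma 8.** Each of the twenty partial orientations extends to an orientation $O_{ij}$ of all edges outside the cores, with net outflow $3\sigma$ at every vertex outside the cores. In $O_{11}$, each such vertex has directed paths of length at most $D+2$ to a core and from a core.

*Proof.* Work in $H_{ij}$. Put $b(v)=\sigma(v)$ at vertices of degree 3, and $b(v)=0$ at vertices of degree 0 or 2. We need an orientation with net outflow $b$ away from the roots. Identify all roots. By (T1), it suffices to show that $|b(X)|\le d_{H_{ij}}(X)$ for all sets $X$ containing no root.

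Otherwise, for some sign $s$, choose a minimal such $X$ with $-s\,b(X)>d_{H_{ij}}(X)$. Minimality implies that every $v\in X$ has more than $(\deg v+s\,b(v))/2$ neighbours in $X$. Thus each vertex of $X$ has at least two neighbours in $X$, and those of degree 3 and sign $s$ have all three. By induction, every edge inside $X$ is $n$-blocked for all $n$, a contradiction.

In the resulting orientation of $H_{ij}$, an arc entering a positive non-root vertex is followed by arcs along all its other edges. An arc entering a negative non-root vertex is followed by one arc. Hence an arc from which no root can be reached in $D$ further steps would be $D$-blocked for $s=+1$. The same argument with $s=-1$ applies backwards.

Every vertex of degree 2 or 3 has an incoming and an outgoing arc. The only vertices outside the cores that are isolated in $H_{11}$ are firing sites. These have an incoming and an outgoing $F$-edge, and are pairwise nonadjacent. The claim about paths follows. ∎

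### 6.4 Spare capacity and correction

On core edges, let $f_0$ send $3/5$ from $+$ to $-$. On all other edges, put

$$f_0=\frac1{10}\sum_{j=1}^{10}\Bigl(\frac35O_{1j}+\frac25O_{2j}\Bigr).$$

Then $\partial f_0=3\sigma$ outside the cores and at their interior vertices. At a boundary vertex of a core, the core edge carries $3/5$, the two reversible legs carry $1/5$ each, and the other two edges carry 1 each. All are directed outwards at a positive vertex and inwards at a negative one, so the total is again $3\sigma$. The only exception is the special leg, which causes an error of at most $1/5$.

Let $E'$ be the set of edges on which $O_{11}$ and $O_{21}$ differ. On $E'$ we have $|f_0|\le\frac9{10}+\frac1{50}=0.92$. The set $E'$ contains all reversible legs of planted gadgets, and has even degree at every vertex outside the cores. Let $M$ consist of the cores and $E'$. It has minimum degree at least 2.

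By Lemma 8, each edge outside the cores lies on a directed walk of $O_{11}$ from a core to a core, of length at most $2D+5$. Choose one such walk for each edge, and let $g$ be the sum of the unit flows along them. On every edge outside the cores, $g$ points along $O_{11}$, and its size is at least 1 and bounded in terms of $D$. Also, $\partial g$ vanishes outside the cores.

Choose a constant integer $q$ so large that $f_1=f_0-g/q$ satisfies:

- $|f_1|\le1-1/q$ outside the cores;
- $|f_1|\le0.95$ on $E'$;
- $3\sigma-\partial f_1$ has $\ell^1$-norm at most $3/10$ on each core.

The first condition can be met because $O_{11}$ has positive weight in $f_0$.

Spread the error on each core evenly over that core. This uses at most $3/10$ on each core edge. With $\omega$ as in Proposition 5, we obtain

$$3\sigma=\partial f+\rho,\qquad|f|\le1-\frac\omega{20},\qquad|\rho|\le\frac{\varepsilon}{20A},\tag{13}$$

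where $\rho$ is supported on the cores.

We now construct $W$. Pair the $E'$-edges at each vertex outside the cores. This decomposes $E'$ into trails with both ends in cores, together with closed trails that we discard. Let $W$ consist of the cores and one edge for each remaining trail of length at most $L_1$, where $L_1$ is a large constant. For large $K$, the girth of $W$ is at least $A$.

Take as ports the core vertices within distance $r_0-2J$ of their centre. Then condition (b) holds with $R=2J$.

Every vertex of degree at most 2 in $W$ is an end of a trail longer than $L_1$. Such a trail with an end in $X$ either lies inside $X$ or uses an edge of $M$ leaving $X$. Hence

$$|X\cap Z|\le2d_\omega(X)+5|X|/L_1.$$

By Lemma 8 and (3),

$$|X|\le5^{D+3}\bigl(|X\cap V(W)|+q\,d_\omega(X)\bigr).$$

So condition (a) holds when $L_1$ is large.

Since $\sigma(V)$ is even, $\rho(V)/6$ is an integer. Apply Proposition 5 to $\rho/6$. For each $u\in T$ with $z(u)\ne0$, let $\zeta_u$ be the restriction of $\sigma$ to one vertex of sign $z(u)$ in $B(u,1)$. Otherwise let $\zeta_u=0$. Then $\sigma'=\sigma-2\zeta$ takes values $\pm1$, and $\sigma'(V)=0$. For every wide bond, (13) gives

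$$3|\sigma'(X)|\le d(X)-\frac{d_\omega(X)}{20}+6\varepsilon\,d_\omega(X)\le\Bigl(1-\frac1{40q}\Bigr)d(X).$$

Every other bond has a side $X$ that is a tree with fewer than $J$ vertices. For it,

$$3|\sigma'(X)|\le3|X|=d(X)-2\le\Bigl(1-\frac2{3J}\Bigr)d(X).$$

The constants were chosen in the order $J,A,r_0,L_0,\kappa,k,\ell,D,q,L_1,K$, and none depends on $G$. Thus (1) holds for an absolute constant $\alpha>3$, and (2) proves Theorem 1. ∎

## 7. The conjecture of Hertrich, Schröder and Steiner

Let $K^+_{3,m}$ be $K_{3,m}$ with one edge $x_1x_2$ added in the part $\{x_1,x_2,x_3\}$. It is shown in [4] that, for $m\ge4$, every drawing of this graph is cell 3-colourable although the graph has no nowhere-zero 3-flow. The conjecture in [4] says that every graph with these two properties can be turned into some $K^+_{3,m}$, $m\ge4$, by identifying vertices (deleting loops but keeping parallel edges).

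For a counterexample, add to $K^+_{3,4}$ two adjacent vertices $a,b$, each joined to $x_1$ and $x_2$. In a modulo-3 orientation, one of $a,b$ is a source and the other is a sink. Their contributions cancel at $x_1$ and $x_2$, so the new graph has no nowhere-zero 3-flow.

Given a drawing of the new graph, take a modulo-3 orientation of the planarization of its $K^+_{3,4}$. Direct the five new curves so that $a$ is a source and $b$ is a sink. This gives a modulo-3 orientation of the whole planarization, so the drawing is cell 3-colourable.

Finally, consider identifications producing a simple graph with at least seven vertices. Identified vertices must also be identified with all their common neighbours. The only nontrivial possibility is therefore to identify $x_3$ with one vertex of degree 3. The result has a triangle with no vertex of degree 3, which no $K^+_{3,m}$ has. The graph itself has 9 vertices and 18 edges, so it is not $K^+_{3,6}$ either. The conjecture is thus false.
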